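\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sN}{\mathsf N}

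\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\title[Quantum unique ergodicity]{Quantum unique ergodicity for\\ real-analytic Siegel modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lindenstrauss and Soundararajan showed that the mass of Hecke-Maass cusp forms on the modular surface becomes equidistributed as the eigenvalue grows. We prove the corresponding statement, the arithmetic quantum unique ergodicity conjecture, for real-analytic Siegel cusp forms of every degree, level, and type. No assumption is made on the direction of the spectral parameters or on the size of the Hecke eigenvalues. The proof rests on non-concentration inequalities for Hecke eigenfunctions that remain valid along non-tempered subgroups, and on an entropy bound relative to the Hecke-invariant sets.
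\end{abstract}

\maketitle

\section{Introduction}

Real-analytic Siegel modular forms go back to Maass \cite{Maass}, who attached to each type $(\alpha,\beta)$ a matrix-valued Laplace operator $\Omega_{\alpha,\beta}$ on the Siegel upper half space $\HH_n$. The forms in its kernel can be studied through their Fourier coefficients. In this way Bringmann, Raum, and Richter \cite{BRR} extend a limit process of Kohnen \cite{Kohnen} and link such forms of degree $2$ to skew-holomorphic Jacobi forms. They also observe that no comparable description is in sight for general eigenfunctions of the invariant differential operators. Yet these general eigenfunctions make up the cuspidal spectrum of $\Gamma\backslash\HH_n$, and a basic question about them is where their mass lies.

The expected answer is the arithmetic quantum unique ergodicity conjecture, due to Rudnick and Sarnak \cite{RS} in negative curvature and to Silberman and Venkatesh \cite{SV1} in higher rank: the mass of Hecke eigenforms equidistributes as the eigenvalue tends to infinity. In degree $1$ this is a theorem of Lindenstrauss \cite{Lin}, completed by Soundararajan \cite{Sound}. Silberman and Venkatesh \cite{SV2} treat compact quotients arising from division algebras of prime degree, for spectral parameters that stay away from the walls of the Weyl chamber. Shem-Tov and Silberman \cite{SS1} treat products of hyperbolic planes and $3$-spaces. For hyperbolic $4$-manifolds the amplification method meets a subgroup that is too large for it \cite{SS2}, an obstacle that de Faveri and Shem-Tov \cite{FS2} have recently overcome for a family of lifts. The same obstacle is present in degree $2$, in the form of $\Sp_1\times\Sp_1\subset\Sp_2$. To our knowledge, the conjecture has remained open in every degree $n\geq2$. (For holomorphic Saito-Kurokawa lifts of growing weight, J\"a\"asaari, Lester, and Saha \cite{JLS} obtain equidistribution under the generalized Riemann hypothesis.)

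In this paper, we prove the conjecture for all Siegel modular varieties. Write $Z=X+iY\in\HH_n$, and let $d^*Z$ be the invariant probability measure on $\Gamma\backslash\HH_n$. Siegel-Maass cusp forms are recalled in Definition \ref{def:SM}.

\begin{thm}\label{main}
Let $n\geq2$, let $\Gamma\subset\Sp_n(\Z)$ be a congruence subgroup, and let $\alpha,\beta\in\R$ with $\alpha-\beta\in\Z$. Let $F_1,F_2,\dots$ be Siegel-Maass cusp forms of type $(\alpha,\beta)$ on $\Gamma$ of norm $1$, which are Hecke eigenforms at all primes outside a fixed finite set. Suppose that the eigenvalue of $F_j$ under $\tr\Omega_{\alpha,\beta}$ tends to infinity in absolute value. Then, for every bounded continuous function $\varphi$ on $\Gamma\backslash\HH_n$,
$$
\lim_{j\to\infty}\int_{\Gamma\backslash\HH_n}\varphi(Z)\,|F_j(Z)|^2\det Y^{\alpha+\beta}\,d^*Z=\int_{\Gamma\backslash\HH_n}\varphi(Z)\,d^*Z .
$$
\end{thm}

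The theorem includes forms that violate the Ramanujan bound or whose spectral parameters move along a wall, such as Saito-Kurokawa lifts of Maass wave forms. It gives no rate, and it does not address holomorphic forms of growing weight.

The proof follows the outline of \cite{Lin}, with three new steps. First, we show that a Hecke eigenfunction cannot concentrate along a subgroup of $\Sp_n(\Q_p)$, even one that is not small in the sense of Marshall \cite{Marshall}. Second, we rule out escape of mass by a maximum principle that uses many primes at once. Unlike the arguments in \cite{Sound,FS1}, it needs no Fourier coefficients. Third, we bound the entropy of a limit measure from below \emph{relative to the Hecke-invariant sets}. As in the work of Rudolph \cite{Rudolph} and Host \cite{Host}, this produces unipotent invariance directly. A single one-parameter flow, singular or not, is therefore enough.

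Section \ref{sec:local} contains the $p$-adic inequalities. In Section \ref{sec:cusp}, we bound the mass of a cusp form near the boundary. In Section \ref{sec:measures}, we introduce a class of measures that contains all limits of Hecke eigenforms. In Section \ref{sec:limit}, we classify its invariant members and deduce Theorem \ref{main}.

\section{Hecke operators on induced representations}\label{sec:local}

In this section $p$ is an odd prime, and implied constants do not depend on $p$ or on the representations involved. Let $\fg$ be the Lie algebra of $\Sp_n\subset\GL_{2n}$, let $G_p:=\Sp_n(\Q_p)$, and let $\cL_p$ be the set of self-dual lattices in $\Q_p^{2n}$, with base point $x_0:=\Z_p^{2n}$.

For $\nu\in\Z^n$ dominant, that is, $\nu_1\geq\dots\geq\nu_n\geq0$, let $T_\nu$ be $p^{-\langle\rho,\nu\rangle}$ times the sum over all lattices in relative position $\nu$, where $\rho:=(n,\dots,1)$. Write $\omega_k:=(1^k,0^{n-k})$ and $A:=T_{\omega_1}$. Thus $A$ is $p^{-n}$ times the sum over the \emph{neighbors} $y$ of $x$, those with $[x:x\cap y]=p$. The $p+1$ members of $\cL_p$ that contain $x\cap y$ form a \emph{line}. The lines through $x$ correspond to their \emph{directions} $v\in\PP(x/px)$. The other points on the line with direction $v$ are
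\begin{equation}\label{neighbor}
y=v^\perp+\Z_p\,p^{-1}\tilde v,
\end{equation}
where $v^\perp\subset x$ is the orthogonal complement modulo $p$ and $\tilde v$ lifts $v$.

Let $H\subset G_p$ be a closed unimodular subgroup and $\sigma$ a unitary representation of $H$. We denote by $\cH(H,\sigma)$ the space of $\Sp_n(\Z_p)$-fixed vectors in $\mathrm{Ind}_H^{G_p}\sigma$. It consists of the $H$-equivariant maps $f:\cL_p\to\sigma$ with
$$
\|f\|^2:=\sum_{x\in H\backslash\cL_p}\frac{\|f(x)\|^2}{\mathrm{vol}(H_x)}<\infty .
$$
The $T_\nu$ are self-adjoint on this space. A sum over $H$-orbits of pairs can be carried out in either order. In particular Schur's test holds: an $H$-invariant kernel whose absolute row and column sums are at most $R$ and $R'$ has norm at most $\sqrt{RR'}$.

\subsection{Parabolic subgroups}
Let $U$ be an isotropic subspace of dimension $r\geq1$, with stabilizer $P$, and let $P^1\subset P$ be the kernel of $|\det_U|$. The \emph{degree} $\log_p\mathrm{vol}(x\cap U)\in\Z$ is a $P^1$-invariant function on $\cL_p$. We write $f_j$ for the part of $f$ of degree $j$.

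\begin{lemma}\label{lem:parabolic}
There are an integer $d=d(n)$ and a set $\cT$ of $O(1)$ Hecke operators, each changing the degree by at most $d$, such that for every $f\in\cH(P^1,\sigma)$ and every character $\lambda$ of the Hecke algebra,
\begin{equation}\label{layer}
\|f_0\|\ll\|f-f_0\|+\sum_{T\in\cT}\sum_{|i|\leq d}\bigl\|\bigl((T-\lambda(T))f\bigr)_i\bigr\| .
\end{equation}
\end{lemma}

\begin{proof}
Write $x_0=U_0\oplus W_0\oplus U_0^*$ with $U_0=x_0\cap U$, and $P=M\sN$ with $M=\GL(U)\times\Sp(W)$. Let $M_0$ be the stabilizer of $x_0$ in $M$. The group $\sN$ is a central extension of $U\otimes W$ by $\Sym^2U$. For a lattice $U'\subset U$, let $\sN(U')$ be the subgroup formed by $U'\otimes W_0$ and $\Sym^2U'$.

Put $\pi:=\mathrm{Ind}_{P^1}^P\sigma$. It is graded by the degree. Let $E_k$ be the projection onto the $\sN(p^{-k}U_0)$-fixed vectors, and $E:=E_0$. Induction in stages identifies $\cH(P^1,\sigma)$ with $E\pi^{M_0}$, on which a Hecke operator acts by
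\begin{equation}\label{action}
Tf=\sum_{y}T(x_0,y)\,\delta_P(m_y)^{1/2}\,\pi(n_ym_y)f,\qquad y=n_ym_yx_0 .
\end{equation}
Here $\delta_P=|\det_U|^{2n-r+1}$. Omitting the $n_y$ gives the Satake transform $T_M$.

The Hecke algebra of $M$ acts on $\pi^{M_0}$ by commuting normal operators, and we need three of them. Let $A_W$ be the analog of $A$ for $\Sp(W)$, with $A_W=0$ if $W=0$. Let $\theta:=\pi(p^{-1}\cdot1_U)$, so that $E_k=\theta^kE\theta^{-k}$. Finally let
$$
t:=p^{\frac{1-r}2}\sum_{[U':U_0]=p}\pi(m_{U'}),\qquad\text{so that}\qquad t^*=p^{\frac{1-r}2}\sum_{[U_0:U']=p}\pi(m_{U'}),
$$
where $m_{U'}\in\GL(U)$ maps $U_0$ to $U'$. We orient the grading so that $t$ raises the degree by $1$ and $\theta$ by $r$. Note that $tE=EtE$.

Sort the neighbors of $x_0$ by their direction $v$. Those with $v\notin U_0^\perp$ form $\sN(U_0)$-orbits of size $p^{2n-r+1}$, one for each $U'$ of index $p$ in $U_0$. Those with $v\in U_0^\perp\setminus U_0$ form orbits of size $p^r$, one for each neighbor of $W_0$. A line with $v\in U_0$ contributes one term of $t$ and $p-1$ translates of $x_0$ by $\Sym^2U$. Hence
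\begin{equation}\label{Aformula}
A=t+Et^*+EA_W+A',\qquad\|A'\|\leq p^{r-n}\leq1,
\end{equation}
where $A'$ preserves the degree.

\smallskip
\emph{Step 1.} We claim that on $\pi^{M_0}$,
\begin{equation}\label{comm}
\|(1-E)t^*E\|\leq2\qquad\text{and}\qquad\|(1-E)A_WE\|\ll1 .
\end{equation}
For $U'$ of index $p$ in $U_0$, let $E_{U'}$ project onto the $\sN(U')$-fixed vectors. Decompose $\pi$ under the characters $\chi$ of $\Sym^2U_0$. If $\chi$ is trivial on $\Sym^2U'$ for two choices of $U'$, then $\chi$ is a quadratic form modulo $p$ that vanishes on two hyperplanes. A third choice forces $\chi=1$. If $\chi=1$, then $\sN(U_0)$ acts through characters of $U_0\otimes W_0$, and a nontrivial one is trivial on at most one $U'\otimes W_0$. Thus $\sum_{U'}(E_{U'}-E)\leq2$. Since $\pi(m_{U'})E=E_{U'}\pi(m_{U'})$, the first bound follows.

For the second, let $u\in E\pi^{M_0}$. For a line $\ell$ of self-dual lattices in $W$ through $W_0$, put $u_\ell:=\sum_{W'\in\ell}\pi(g_{W'})u$, where $g_{W'}W_0=W'$, and let $W_\ell$ be the intersection of the members of $\ell$. The vector $u_\ell$ is fixed by $\Sym^2U_0$ and $U_0\otimes W_\ell$. Distinct $W_\ell$ generate $W_0$, so the vectors $(1-E)u_\ell$ are mutually orthogonal. There are $O(p^{2(n-r)-1})$ of them, and $(1-E)A_Wu=p^{r-n}\sum_\ell(1-E)u_\ell$. It therefore suffices to show that $\|(1-E)u_\ell\|^2\leq2(p+1)\|u\|^2$.

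We work in the space of vectors fixed by $\Sym^2U_0$ and $U_0\otimes W_\ell$. Let $E_{W'}$ project onto those fixed by $U_0\otimes W'$, and decompose under the characters $\chi$ of $p^{-1}\Sym^2U_0$. If $\chi=1$, then the $E_{W'}$ are mutually orthogonal apart from their common range, which lies in the range of $E$. If $\chi\neq1$, choose $e\in U_0$ with $\chi(p^{-1}e^2)\neq1$. Then
$$
\sum_{W'\in\ell}E_{W'}\leq\sum_{W'\in\ell}\frac1p\sum_{w\in W'/W_\ell}\pi(e\otimes w)=1+\frac1p\sum_{w\in W_\ell^\vee/W_\ell}\pi(e\otimes w).
$$
By the Heisenberg relation the last term has square $1$, so the left side is at most $2$. The required bound follows in both cases.

\smallskip
\emph{Step 2.} We claim that for $u\in E\pi^{M_0}$ and $k\geq1$,
\begin{equation}\label{shallow}
\|(1-E_k)u\|\ll_k\|tu\| .
\end{equation}
The projections $E_{U'}$ commute, by their description in Step 1. Let $\Pi_{U'}$ project onto the part of the range of $E_{U'}$ that is killed by all the others. Then
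$$
\|tu\|^2=\|t^*u\|^2\geq p^{1-r}\sum_{U'}\|\Pi_{U'}\pi(m_{U'})u\|^2 .
$$
Conjugation by $m_{U'}^{-1}$ turns $\Pi_{U'}$ into the analogous projection $\Pi_e$ for the pair $U_0\subset U_0+\Z_pp^{-1}e$, where $e\in U_0$ is primitive. Since $u$ is fixed by $M_0$, we get $\|tu\|\geq\|\Pi_eu\|$ for every such $e$.

Decompose $u$ under $p^{-2}\Sym^2U_0$. The characters that occur are quadratic forms $b$ on $U_0$ modulo $p^2$. The component of $b$ is fixed by $\Pi_e$ if $b(e)$ is a unit, since the resulting character has order $p^2$. It is also fixed if $b=pb'$ and $b'(e)$ is a unit, since the resulting form modulo $p$ has rank $1$. If $b=0$, decompose further under $p^{-1}U_0\otimes W_0$; then $\Pi_e$ fixes the characters that are nontrivial on $p^{-1}e\otimes W_0$. So every component of $(1-E_1)u$ is retained for at least a third of all $e$. Averaging over $e$ gives (\ref{shallow}) for $k=1$.

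By the adjoint of (\ref{comm}), conjugated by $\theta$,
$$
\|tE_1u\|=\|E_1tu-E_1t(1-E_1)u\|\leq\|tu\|+2\|(1-E_1)u\|\ll\|tu\| .
$$
The general case follows by induction, applied to $\theta^{-1}E_1u$.

\smallskip
\emph{Step 3.} The element $\theta$ is a root of the monic polynomial whose roots are its Weyl conjugates. So $\sum_i\theta^i(C_i)_M=0$, where the $C_i$ are combinations of $T_\nu$ with $\nu$ bounded in terms of $n$. Let $\cT$ consist of $A$ and the $C_i$, take $d$ large, and let $\varepsilon$ be the right side of (\ref{layer}).

The $n_y$ in (\ref{action}) have bounded denominators. Hence $E_kC_if=E_k(C_i)_Mf$ once $k$ is large in terms of $n$. For a fixed large $k$ we obtain $\sum_i\theta^iE_{k-i}C_if=0$. Choose $i$ with $|\lambda(C_i)|$ maximal; this maximum is at least $1$. The component of degree $ri$ of the relation gives
\begin{equation}\label{deep}
\|E_kf_0\|\leq\|E_{k-i}f_0\|\ll\varepsilon .
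\end{equation}

\smallskip
\emph{Step 4.} Put $B:=A_W-\lambda(A)$. By (\ref{Aformula}) and (\ref{comm}),
$$
\|tf_{-1}+Bf_0+t^*f_1\|\ll\|f_0\|+\varepsilon\qquad\text{and}\qquad\|tf_0+Bf_1+t^*f_2\|\ll\varepsilon .
$$
Let $R\geq1$ and use the joint spectral decomposition of $|t|$ and $|B|$, which preserve the degree. By the first estimate, the part of $f_0$ on which $|B|>R(1+|t|)$ has norm $O((\|f_0\|+\varepsilon)/R)$. By the second, the part on which $|B|\leq R(1+|t|)$ and $|t|\geq1/R$ has norm $O(R^2\varepsilon)$.

Let $u$ be the remaining part, and put $\eta:=\|f_0\|/R+R^2\varepsilon$. Then $\|f_0-u\|$, $\|(1-E)u\|$, and $\|tu\|$ are $O(\eta)$. Hence $tEu=Etu-Et(1-E)u$ is $O(\eta)$ by (\ref{comm}), and (\ref{shallow}) gives $\|(1-E_k)f_0\|\ll\eta$. With (\ref{deep}) we find $\|f_0\|\ll\|f_0\|/R+R^2\varepsilon$. Now take $R$ to be a large constant.
\end{proof}

\subsection{Centralizers}
Let $s\in\fg(\Z_p)$ with $p\nmid\tr(s^2)$, and let $H$ be its centralizer, which is unimodular. For $x\in\cL_p$, let $o(x)\geq0$ be the least integer with $p^{o(x)}sx\subset x$. Put $\cY:=\{o=0\}$.

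\begin{lemma}\label{lem:centralizer}
For all $f\in\cH(H,\sigma)$ and $\lambda\in\R$,
$$
\|1_\cY f\|\ll\|f-1_\cY f\|+\|1_{\{o\leq2\}}(A-\lambda)f\| .
$$
\end{lemma}

\begin{proof}
The number $o(x)$ is the order of the pole on $x$ of the quadratic form $q(w):=\langle w,sw\rangle$. Let $q_x$ be the reduction of $p^{o(x)}q$ to $x/px$. If $x\in\cY$, then $q_x$ has rank at least $2$, because elements of $\fg$ of rank at most $1$ have square zero. Call a line through $x\in\cY$ \emph{transversal} if its direction $v$ satisfies $q_x(v)\neq0$. We use three facts.

\begin{enumerate}[(i)]
\item A line that is not contained in $\cY$ meets it in at most two points. Indeed, if $x,x'\in\cY$ are neighbors, then $pq$ induces a quadratic form on the plane $(x+x')/(x\cap x')$, whose zeros are the points of $\cY$ on the line. If the line is contained in $\cY$, then $q$ is integral on $x+x'$, and the direction lies in the radical of $q_x$.

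\item A point $y\notin\cY$ has at most four neighbors $x\in\cY$. Indeed, $q_y$ vanishes on the hyperplane $(x\cap y)/py$, which leaves at most two lines.

\item If $y\neq x$ lies on a transversal line through $x$, then by (\ref{neighbor}) we have $o(y)=2$, and $q_y$ has rank $1$ with radical $(x\cap y)/py$. Hence $x$ is the only neighbor of $y$ in $\cY$. We write $x=y^\circ$. The other neighbors of $x$ have $o\leq1$.
\end{enumerate}
These facts also hold with $p^kq$ in place of $q$.

For $e$ supported on $\cY$, put $(Se)(y):=p^{-n}e(y^\circ)$ at the points $y$ of (iii), and $Se:=0$ elsewhere. Then $\langle e,ASe\rangle=\|Se\|^2\asymp\|e\|^2$. By (ii) and Schur's test, $1_\cY A(1-1_\cY)$ has norm $O(1)$. The main point is that
\begin{equation}\label{double}
Ce:=(1-1_\cY)ASe-S1_\cY Ae\qquad\text{satisfies}\qquad\|Ce\|\ll\|e\| .
\end{equation}

The value of $ASe$ at $z\notin\cY$ is $p^{-2n}\sum e(x)$, summed over the paths $x,y,z$ with $x=y^\circ$. Paths within a single line contribute $(p-1)p^{-n}Se$. If the directions of the two lines at $y$ are not orthogonal, then the second line is transversal for $p^2q$, so $z$ determines the path. There are $O(p^{4n})$ paths from each $x$, and Schur's test bounds this contribution by $O(\|e\|)$.

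There remain the $O(p^{4n-1})$ paths from each $x$ whose two directions at $y$ are distinct and orthogonal. For these $pz\subset x$, and the image of $pz$ in $x/px$ is a plane $\Pi$. The members of $\cL_p$ that contain $x\cap z$ are the Lagrangians of the four-dimensional space $(x+z)/(x\cap z)$. The points $x$ and $z$ have $p+1$ common neighbors, one on each line through $x$ with direction in $\Pi$. Moreover, $o(z)=2$, and $q_z$ is the pullback of $q_x|_\Pi$ under $z/(x\cap z)\cong\Pi$. By Schur's test, any invariant family of these paths in which each $z$ comes from $O(1)$ points $x$ contributes $O(\|e\|)$.

If $q_x|_\Pi$ has rank $2$, then $q_z$ determines $x\cap z$. Every point of $\cY$ that contains $x\cap z$ lies on one of the at most two lines through $x$ whose direction is a zero of $q_x|_\Pi$. By (i) there are at most three such points, so this family is harmless.

If $q_x|_\Pi$ has rank $1$, then there are $p$ paths from $x$ to $z$, and the last common neighbor $x'$ has $o(x')\leq1$. By (ii) for $pq$, the point $z$ leaves at most four choices for $x'$. If $x'\notin\cY$, then there are at most four choices for $x$, and this family is harmless too. The case $x'\in\cY$ occurs exactly when $x'=z^\circ$ and the lines from $x'$ to $x$ and to $z$ have orthogonal directions.

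Let $u$ be the direction from $x'=z^\circ$ to $z$. For each direction $w$ at $x'$, let $e_w$ be the sum of $e$ over the points other than $x'$ of the corresponding line. Up to $O(\|e\|)$, we have shown that
$$
(Ce)(z)=p^{-2n}\sum_w\bigl(p\,1_{w\perp u}-1\bigr)e_w .
$$
The matrix $(p1_{w\perp u}-1)$ has norm $p^n$: it acts by $-1$ on constants, and its square is $p^{2n}$ on their complement. Each $u$ carries $p$ points $z$. So the sum of $\|(Ce)(z)\|^2$ over $z^\circ=x'$ is at most $p^{1-2n}\sum_w\|e_w\|^2$. By (i), only $O(p^{2n-3})$ lines through a point lie in $\cY$, and on any other line $e_w$ has at most one term. Summing over $x'$ and using the Cauchy-Schwarz inequality, we get $O\bigl(p^{1-2n}(p^2p^{2n-3}+p^{2n-1})\|e\|^2\bigr)$. This proves (\ref{double}).

Now put $e:=1_\cY f$, $f':=f-e$, and $R:=1_{\{o\leq2\}}(A-\lambda)f$. Then
\begin{gather*}
\langle R,Se\rangle=\|Se\|^2+\langle f',(A-\lambda)Se\rangle,\\
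(1-1_\cY)(A-\lambda)Se=Ce+S1_\cY(R-Af').
\end{gather*}
Hence $\|e\|^2\ll\|R\|\|e\|+\|f'\|(\|e\|+\|R\|+\|f'\|)$, which gives the claim.
\end{proof}

\subsection{Semisimple subgroups}

\begin{lemma}\label{lem:semisimple}
Let $H$ be one of the following groups:
\begin{enumerate}[(a)]
\item the group of $\Q_p$-points of a fixed proper connected $\Q$-subgroup of $\Sp_n$ that acts absolutely irreducibly and is split at $p$;
\item the group $\Sp_a(\Q_p)\times\Sp_b(\Q_p)$ of an orthogonal splitting of $x_0$, with $a,b\geq1$.
\end{enumerate}
Put $\cY:=Hx_0$. If $p$ is large, then every Hecke eigenvector $f\in\cH(H,\sigma)$ satisfies $\|1_\cY f\|\ll\|f-1_\cY f\|$.
\end{lemma}

The groups in (a) are small in the sense of \cite{BK,Marshall}. Those in (b) are not.

We first recall some consequences of Macdonald's formula \cite{Macdonald}. A character of the Hecke algebra has Satake parameters $z=(z_i)$ with $|z_1|\geq\dots\geq|z_n|\geq1$. Its value $P_\nu(z)$ on $T_\nu$ is the irreducible character $\chi_\nu(z)$ of $\SO_{2n+1}(\C)$, plus boundedly many terms $O(p^{-1})\chi_{\nu'}(z)$ with $\nu'<\nu$. In particular,
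\begin{equation}\label{Pbound}
|P_\nu(z)|\ll(1+\nu_1)^{n^2}|z^\nu| .
\end{equation}
A product $P_\nu P_{\nu'}$ is a nonnegative combination of $P_{\nu''}$ with $\nu''\leq\nu+\nu'$, and $1\leq P_\nu(1,\dots,1)\ll_\nu1$.

Suppose that $p\to\infty$ along a sequence for which the simple roots $z_i/z_{i+1}$ (with $z_{n+1}:=1$) converge in $\PP^1(\C)$. Let $L$ be the Levi subgroup spanned by those with a finite limit, and let $\zeta$ be a point of the torus at which they take these limits. In $\chi_\nu(z)/z^\nu$, only the weights that differ from $\nu$ by roots of $L$ survive. So
\begin{equation}\label{limit}
P_\nu(z)/z^\nu\longrightarrow\chi^L_\nu(\zeta)/\zeta^\nu .
\end{equation}
By Weyl's formula, $\nu\mapsto\chi_\nu^L(\zeta)$ extends to an exponential polynomial on $\Z^n$. It equals $1$ at $\nu=0$, and it is antisymmetric under the shifted action of the Weyl group of $L$.

\begin{proof}[Proof of Lemma \ref{lem:semisimple}]
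Let $\omega$ be the joint spectral measure of the Hecke algebra for a unit vector supported on $\cY$. It suffices to show that its atoms have mass at most $1-c$, with $c>0$ fixed. For then $e=1_\cY f$ satisfies $\|e\|^2=\langle e,f\rangle\leq\sqrt{1-c}\,\|e\|\|f\|$. So suppose that $\omega(\{z\})\to1$ along a sequence with $p\to\infty$. We pass to subsequences freely.

\smallskip
(a) The group $H$ is semisimple. Let $\fh$ be its Lie algebra and $\varpi$ the highest weight of the standard representation $V$. Then $\fg=\Sym^2V$ contains the irreducible module $V_{2\varpi}$. If this module were contained in $\fh$, then $\fh$ would contain $v^2$, $w^2$, and hence $vw$, for generic $v,w$ in the cone of highest weight vectors. This would force $\fh=\fg$. So $V_{2\varpi}$ embeds in $\fg/\fh$, and $2\varpi$ is not a root.

Every dominant root is a weight of $\Sym^2V$, hence at most $2\varpi$. So all roots are weights of $V_{2\varpi}$. It follows that the sum of the absolute values of the weights of a nonzero cocharacter is strictly larger on $\fg/\fh$ than on $\fh$. By the Cartan decomposition of $H$, there are only $O_\nu(p^{\langle\rho,\nu\rangle-1})$ points of $\cY$ in position $\nu\neq0$ from $x_0$.

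Thus $\omega(P_\nu)\to0$ for $\nu\neq0$, and $\omega(P_\nu^2)\ll_\nu1$. The Cauchy-Schwarz inequality gives $P_\nu(z)\to0$ for all $\nu\neq0$. This is impossible, since $P_{\omega_1}^2$ is a bounded combination of the $P_\nu$ in which $P_0=1$ has coefficient at least $1$.

\smallskip
(b) The measure $\omega$ is an average of the measures that belong to irreducible spherical $\sigma$. So we may assume that $\sigma$ is of this kind, with parameters $z'\in\C^a$ and $z''\in\C^b$. Unitarity implies
\begin{equation}\label{unitary}
|z'_a|\leq p\qquad\text{and}\qquad|z''_b|\leq p
\end{equation}
(see \cite{MuT}). Indeed, suppose that $|z_a'|>p$, and induce from the spherical representation of $\GL_a$ with parameters $tz'$, where $t\geq1$. All rank one factors of the standard intertwining operator are invertible, so the induced representation is irreducible, and it is Hermitian. Unitarity at $t=1$ would persist for all $t$, although the Hecke eigenvalues are unbounded.

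The moments of $\omega$ are
\begin{equation}\label{moments}
\omega(P_\nu)=p^{-\langle\rho,\nu\rangle}\sum_{\nu',\nu''}p^{\langle\rho_a,\nu'\rangle+\langle\rho_b,\nu''\rangle}P_{\nu'}(z')P_{\nu''}(z''),
\end{equation}
summed over the dominant $\nu',\nu''$ whose entries together form $\nu$. Let $\tau_1\geq\dots\geq\tau_n$ be the numbers $p^{a+1-i}|z'_i|$ and $p^{b+1-j}|z''_j|$ in decreasing order, and put $\eta_k:=\tau_k/p^{n+1-k}$. Define $\kappa_1\geq\dots\geq\kappa_n\geq\kappa_{n+1}:=1$ by letting $k\mapsto\log\kappa^{\omega_k}$ be the least nondecreasing concave majorant of $k\mapsto\log\eta^{\omega_k}$ on $\{0,\dots,n\}$. Then $\eta^\nu\leq\kappa^\nu$ for dominant $\nu$, and (\ref{Pbound}) gives
\begin{equation}\label{mombound}
|\omega(P_\nu)|\ll(1+\nu_1)^{n^2}\eta^\nu .
\end{equation}
Expand $P_\nu^{2m}$ in the basis $(P_{\nu'})$, apply (\ref{mombound}), and let $m\to\infty$. This shows that $|P_\nu|\leq P_\nu(1,\dots,1)\kappa^\nu$ on the support of $\omega$. Consequently,
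\begin{equation}\label{atom}
P_\nu(z)=\omega(P_\nu)+o(\kappa^\nu).
\end{equation}

We claim that $|z_k|\asymp\kappa_k$ for all $k$. The bounds for the $P_{\omega_k}(z)$ show that the $k$-th elementary symmetric function of the $z_i+z_i^{-1}$ is $O(\kappa^{\omega_k})$. By concavity, $|z^{\omega_k}|\ll\kappa^{\omega_k}$.

Now let $k$ be an index with $\kappa_k/\kappa_{k+1}\to\infty$. The majorant touches at $k$, so $\eta^{\omega_k}=\kappa^{\omega_k}$ and $\eta_k\geq\kappa_k$, and $\eta_{k+1}\leq\kappa_{k+1}$ if $k<n$. Suppose that $\tau_1,\dots,\tau_k$ consist of $i$ numbers from $z'$ and $j$ from $z''$. If $0<i<a$, then $|z'_i/z'_{i+1}|\geq\eta_k/\eta_{k+1}\to\infty$. If $i=a$, then $|z_a'|\geq\eta_k\to\infty$. So $P_{\omega_i}(z')\sim(z')^{\omega_i}$ by (\ref{limit}), and likewise for $z''$. The other terms of (\ref{moments}) for $\nu=\omega_k$ are smaller by a factor $O(\tau_{k+1}/\tau_k)=o(1)$. Thus $|\omega(P_{\omega_k})|\sim\kappa^{\omega_k}$, and (\ref{atom}) gives $|z^{\omega_k}|\gg\kappa^{\omega_k}$.

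Up to $O(1)$, the function $\log\kappa^{\omega_k}$ is linear between such indices and constant after the last one. Since $\log|z^{\omega_k}|$ is concave and nondecreasing, the claim follows.

Suppose that $\eta^{\omega_k}=o(\kappa^{\omega_k})$ for some $k$. Then (\ref{limit}), (\ref{mombound}), and (\ref{atom}) show that $\chi_\nu^L(\zeta)=0$ for all strictly dominant $\nu$. A nonzero exponential polynomial cannot do this. Hence $\eta_k\asymp\kappa_k$ for all $k$, and $\tau_k/\tau_{k+1}\gg p$.

Let $I'$ and $I''$ be the sets of positions in $\tau$ that come from $z'$ and from $z''$. In the limit only the term $\nu'=\nu|_{I'}$, $\nu''=\nu|_{I''}$ of (\ref{moments}) survives. Applying (\ref{limit}) to $z$, $z'$, and $z''$, we obtain
\begin{equation}\label{factor}
\chi_\nu^L(\zeta)=g'(\nu|_{I'})\,g''(\nu|_{I''})
\end{equation}
with exponential polynomials $g',g''$. This holds for dominant $\nu$, hence on $\Z^n$.

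Say $n\in I'$, and let $k:=\max I''$. By (\ref{unitary}) we have $\tau_k\leq p^2$, so $1\leq\kappa_k\asymp\eta_k\leq p^{k+1-n}$. Therefore $k=n-1$, and $z_{n-1}$ and $z_n$ are bounded. So $z_{n-1}/z_n$ is a root of $L$, and the matrix
$$
(i,j)\longmapsto\chi^L_{(0,\dots,0,i-1,j)}(\zeta)
$$
is antisymmetric. By (\ref{factor}) it has rank at most $1$, so it vanishes. But its entry at $(1,0)$ is $1$.
\end{proof}

\section{Siegel-Maass forms near the boundary}\label{sec:cusp}

Let $G:=\Sp_n(\R)$. For $g=\left(\begin{smallmatrix}*&*\\C&D\end{smallmatrix}\right)\in G$, set
$$
\bigl(F|_{(\alpha,\beta)}\,g\bigr)(Z):=\det(CZ+D)^{\beta-\alpha}\,|\det(CZ+D)|^{-2\beta}\,F(g\circ Z).
$$

\begin{defn}\label{def:SM}
A Siegel-Maass cusp form of type $(\alpha,\beta)$ on $\Gamma$ is a real-analytic function $F:\HH_n\to\C$ with the following properties:
\begin{enumerate}[(1)]
\item $F|_{(\alpha,\beta)}\,\gamma=F$ for all $\gamma\in\Gamma$.
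\item $F$ is an eigenfunction of the differential operators that commute with $|_{(\alpha,\beta)}$.
\item The function $\Phi(g):=(F|_{(\alpha,\beta)}\,g)(iI_n)$ has moderate growth, and its constant terms along all proper rational parabolic subgroups vanish.
\end{enumerate}
\end{defn}

Thus $\Phi$ is a cusp form on $\fX:=\Gamma\backslash G$, and $|\Phi(g)|^2=|F(Z)|^2\det Y^{\alpha+\beta}$ for $Z=g\circ iI_n$. In particular, $\Phi$ decreases rapidly.

\subsection{Hecke operators and heights}\label{ssec:covers}
We may assume that $\Gamma=\Gamma(N)$, where $N$ is divisible by $4$ and by the excluded primes. Let $\Delta\subset\Sp_n(\Q)$ consist of the elements that are integral at the primes dividing $N$ and congruent to $1$ modulo $N$. Let $\cL$ be the restricted product of the $\cL_p$ for $p\nmid N$, viewed as a set of lattices in $\Q^{2n}$ with base point $x_0=\Z^{2n}$. By strong approximation $\cL=\Delta/\Gamma$, and so $\fX=\Delta\backslash(G\times\cL)$. The Hecke operators act on the second coordinate. They also act on the covers
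$$
\fX_D:=D\backslash(G\times\cL)\qquad(D\subset\Delta\text{ a subgroup}).
$$

For a subspace $U\subset\Q^{2n}$, let $h_U(g,x)$ be minus the logarithm of the covolume of $g^{-1}(x\cap U)$ in its real span. Following Eskin, Margulis, and Mozes \cite{EMM}, put $c_r:=r(2n-r)$ and
$$
\hgt:=\max\Bigl(0,\ \max_{0<\dim U<2n}\frac{h_U}{c_{\dim U}}\Bigr).
$$
This is a proper continuous function on $\fX$. We have $h_U+h_{U'}\leq h_{U\cap U'}+h_{U+U'}$ and $h_{U^\perp}=h_U$. This has two consequences at points where $\hgt>0$. First, taking $U'=U^\perp$ shows that the maximum is attained by an isotropic subspace. Second, since $c_{r-i}+c_{r+i}=2c_r-2i^2$,
\begin{equation}\label{unique}
\text{at most one $U$ of dimension $r$ has }h_U>(c_r-1)\hgt .
\end{equation}

The lemmas of Section \ref{sec:local} apply to $L^2(\fX_D)$ as follows. Replacing the factor $\cL_p$ by $G_p$ gives a unitary representation of $G_p$ whose spherical vectors form $L^2(\fX_D)$. If $D\subset H$, then the underlying space maps equivariantly to $H\backslash G_p$. Mackey's imprimitivity theorem then identifies $L^2(\fX_D)$ with some $\cH(H,\sigma)$. If $D$ stabilizes an isotropic subspace $U$ and $h_0\in\R$, then the map to $P\backslash G_p$ and the integer $\lfloor(h_U-h_0)/\log p\rfloor$ together give an equivariant map to $P^1\backslash G_p$. So Lemma \ref{lem:parabolic} applies, with this integer as the degree.

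\subsection{Non-escape of mass}

\begin{thm}\label{thm:cusp}
There is $\delta>0$, depending only on $n$, such that every cuspidal Hecke eigenform $\Phi$ on $\fX$ of norm $1$ satisfies
$$
\int_{\hgt\geq R}|\Phi(g)|^2\,dg\ll_{n,N}e^{-\delta R/2}\qquad(R\geq0).
$$
\end{thm}

\begin{proof}
Let $M(R)$ be the integral. With $d$ as in Lemma \ref{lem:parabolic}, put $\delta:=1/(4d)$ and $\psi(R):=\delta(R-\sqrt R)$. By rapid decay, $M(R)e^{\psi(R)}$ attains its maximum on $[1,\infty)$ at some $R_0$. It suffices to bound $R_0$ in terms of $n$ and $N$. So let $R_0$ be large, and put $M_0:=M(R_0)>0$.

\smallskip
\emph{Localization.} We have $\delta/2\leq\psi'\leq\delta$. Hence the set $R_0\leq\hgt\leq R_0+2/\delta$ has mass at least $M_0/2$. There are finitely many $\Delta$-orbits of isotropic subspaces. So on a part of this set of mass $\gg M_0$, the height is attained in the orbit of a single $U$, of dimension $r$ say. Let $D\subset\Delta$ be its stabilizer, put $h:=h_U$, and let $f\in L^2(\fX_D)$ be the restriction of $\Phi$ to
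$$
\Bigl\{h\geq\bigl(c_r-\tfrac12\bigr)R_0,\quad\hgt\leq\bigl(1+\tfrac1{2c_r}\bigr)R_0\Bigr\}.
$$
This set injects into $\fX$ by (\ref{unique}). For an interval $J$, write $1_J$ for the indicator function of $h\in J$. With $I:=[c_rR_0,c_r(R_0+2/\delta)]$, we have $\|1_If\|^2\gg M_0$.

Let $Q:=e^{\epsilon R_0}$, where $\epsilon>0$ is small in terms of $n$. From now on, $p$ runs over the primes in $[Q,2Q]$. Put $s:=\psi'(R_0)/c_r\leq\delta$ and $J_l:=I+l\,[\log Q,\log2Q]$. Since $\hgt\geq h/c_r$ and $\psi''(R)=\frac\delta4R^{-3/2}$, the choice of $R_0$ gives
\begin{equation}\label{concave}
\|1_{J_l}f\|^2\ll Q^{-sl}e^{-c\sqrt{R_0}}M_0\qquad(0<|l|\leq4d),
\end{equation}
with $c>0$ depending only on $n$.

An operator $T\in\cT$ at $p$ has norm $Q^{O(1)}$, and it changes $h$ and $\hgt$ by $O(\log Q)$. Let $\lambda(T)$ be its eigenvalue on $\Phi$. Where $h=c_rR_0+O(\log Q)$, the function $(T-\lambda(T))f$ is supported near the cutoff in $\hgt$, and it only involves values of $f$ with $\hgt\geq(1+\frac1{4c_r})R_0$. For small $\epsilon$, its square norm on this region is therefore at most
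\begin{equation}\label{residual}
Q^{O(1)}e^{-\delta R_0/(8c_r)}M_0\leq Q^{-4}M_0 .
\end{equation}

\smallskip
\emph{A bounded Hecke relation.} Fix $p$. Let $T^{(j)}$ be the part of $T-\lambda(T)$ that lowers $h$ by $j\log p$. For a tuple $\mathbf u=(u_j)_{|j|\leq2d}$ in $L^2(\fX_D)$, put
$$
(\cR\mathbf u)_{T,i}:=\sum_jT^{(j-i)}u_j\qquad(T\in\cT,\ |i|\leq d).
$$
If the component with index $j$ is given the shifted height $h-j\log p$, then $\cR$ preserves shifted heights. Apply Lemma \ref{lem:parabolic} on each interval of shifted heights of length $\log p$. This gives $\|u_0\|^2\ll\sum_{j\neq0}\|u_j\|^2+\|\cR\mathbf u\|^2$.

Put $\Theta:=\cR^*\cR(1+\cR^*\cR)^{-1}$, and let $(\Theta_{p,j})_{|j|\leq2d}$ be its middle row. Then $\|\Theta_{p,j}\|\leq1$, and $\Theta_{p,j}$ lowers $h$ by $j\log p$. The identity
$$
\langle\Theta\mathbf v,\mathbf v\rangle=\min_{\mathbf u}\bigl(\|\mathbf v-\mathbf u\|^2+\|\cR\mathbf u\|^2\bigr)
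$$
shows that $\Theta_{p,0}\gg1$. We also have $\|\Theta\mathbf u\|\leq\|\cR\mathbf u\|$. Apply this to $(f,\dots,f)$, cut off to an interval of shifted heights, and use (\ref{residual}). We find
\begin{equation}\label{relation}
\Bigl\|1_{I-j\log p}\sum_i\Theta_{p,i}f\Bigr\|^2\ll Q^{-4}M_0\qquad(|j|\leq2d).
\end{equation}
Operators attached to different primes commute with each other and with each other's adjoints, since they act on different factors of $\cL$.

\smallskip
\emph{The contradiction.} Put
$$
B_p:=\sum_jQ^{-sj}\,\Theta_{p,j}^*\Theta_{p,j}\qquad\text{and}\qquad\cN:=\sum_pB_p .
$$
These operators commute with each other and with $h$. We have $1\ll B_p\ll Q^{1/2}$, and so $Q/\log Q\ll\cN\ll Q^{3/2}$. Choose $\Lambda\gg Q/\log Q$ with
$$
\|1_{[\Lambda,2\Lambda]}(\cN)\,1_If\|^2\gg M_0/\log Q,
$$
and put $f_p:=1_{[0,2\Lambda]}(\cN-B_p)f$. This cutoff commutes with the operators at $p$, so $f_p$ also satisfies (\ref{relation}). The cutoff equals $1$ where $\cN\leq2\Lambda$ and $0$ where $\cN>3\Lambda$. Hence, for every interval $J$,
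$$
\sum_p\langle B_p1_If_p,f_p\rangle\gg\frac{\Lambda M_0}{\log Q}\qquad\text{and}\qquad\sum_p\langle B_p1_Jf_p,f_p\rangle\leq3\Lambda\|1_Jf\|^2 .
$$
Choose an index $j$ that contributes most to the first sum. By (\ref{relation}) for $f_p$, the second inequality, and (\ref{concave}),
\begin{align*}
\frac{\Lambda M_0}{\log Q}&\ll Q^{-sj}\sum_p\|\Theta_{p,j}1_If_p\|^2\\
&\ll\sum_{i\neq j}Q^{-sj}\sum_p\|\Theta_{p,i}1_{J_{i-j}}f_p\|^2+Q^{-2}M_0\\
&\ll\Lambda\sum_{i\neq j}Q^{s(i-j)}\|1_{J_{i-j}}f\|^2+Q^{-2}M_0\ \ll\ \Lambda M_0\,e^{-c\sqrt{R_0}} .
\end{align*}
Since $\log Q=\epsilon R_0$, this bounds $R_0$.
\end{proof}

\section{Hecke measures}\label{sec:measures}

A limit of the measures $|\Phi|^2dg$ remembers the Hecke relations if one keeps track of all products $\Phi(g,x)\overline{\Phi(g,y)}$. This leads to the following notion.

\begin{defn}\label{def:Hecke}
A probability measure $\mu$ on $\fX$ is a Hecke measure if there are complex Radon measures $\mu_{x,y}$ on $G$, for $x,y\in\cL$, with the following properties:
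\begin{enumerate}[(1)]
\item $\mu_{x_0,x_0}$ is the lift of $\mu$, and $\gamma_*\mu_{x,y}=\mu_{\gamma x,\gamma y}$ for all $\gamma\in\Delta$.
\item The matrix $(\mu_{x,y}(B))$ is positive semidefinite for every bounded Borel set $B$.
\item The functions $x\mapsto\mu_{x,y}$ are eigenfunctions of all $T_\nu$ at all $p\nmid N$, with real eigenvalues that do not depend on $y$.
\end{enumerate}
\end{defn}

A Hecke measure is the square norm of a vector-valued eigenfunction. To see this, choose a probability measure $\tilde\mu$ on $G$ whose null sets are the common null sets of the $\mu_{x,x}$. It is quasi-invariant under $\Delta$. For almost all $g$, the densities $d\mu_{x,y}/d\tilde\mu(g)$ form the Gram matrix of vectors $\phi(g,x)$ that span a Hilbert space $\mathcal V_g$. The map $x\mapsto\phi(g,x)$ is a Hecke eigenfunction. By (1), the group $\Delta$ acts unitarily on the bundle of $\mathcal V_g$-valued half-densities, and $\phi\,d\tilde\mu^{1/2}$ is an invariant section over $G\times\cL$.

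Let $\cH_D$ be the space of $D$-invariant sections that are square-integrable over $\fX_D$. The measure $\|\phi\|^2d\tilde\mu$ on $\fX_D$ is the lift of $\mu$. By the imprimitivity theorem, the lemmas of Section \ref{sec:local} apply to $\cH_D$ exactly as in Section \ref{ssec:covers}.

For the rest of this section, let $\mu$ be a Hecke measure. Let $\xi\in\fg(\R)$ be a nonzero symmetric matrix, and put $\xi_g:=g\xi g^{-1}$. Our first result plays the role of the non-concentration theorems in \cite{SS1,SS2}.

\begin{prop}\label{prop:rational}
For $\mu$-almost every $\Gamma g$, the matrix $\xi_g$ lies in no proper rational subspace of $\fg$.
\end{prop}

\begin{proof}
Fix a rational subspace $0\neq\mathfrak v\neq\fg$. Let $\cZ$ be the set of $g$ for which $\mathfrak v$ is the smallest rational subspace containing $\xi_g$. There are countably many $\mathfrak v$, so it suffices to show that $f:=1_\cZ\phi$ vanishes.

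Let $H$ be the identity component of the stabilizer of $\mathfrak v$. It is a proper $\Q$-subgroup, because $\fg$ is simple. Put $D:=\Delta\cap H(\Q)$. If $g$ and $\gamma g$ both lie in $\cZ$, then $\gamma$ stabilizes $\mathfrak v$. So the map $D\backslash(\cZ\times\cL)\to\fX$ has bounded fibers, and $f$ is a Hecke eigenvector in $\cH_D$.

Suppose that $H$ is not reductive. Let $V_1$ be the fixed space of its unipotent radical. Then $U:=V_1\cap V_1^\perp$ is a nonzero rational isotropic subspace stabilized by $H$. Lemma \ref{lem:parabolic}, with degree $\lfloor h_U/\log p+\frac12\rfloor$, gives $\|f_0\|\ll\|f-f_0\|$. As $p\to\infty$ we have $f_0\to f$. Hence $f=0$.

Suppose that $H$ is reductive. Over a number field, $H$ is then absolutely irreducible, or it preserves a proper nondegenerate subspace, or it preserves two complementary Lagrangians. In the last case it centralizes the element $s\in\fg$ that acts on them by $1$ and $-1$. Let $p$ run through the large primes that split completely in a suitable number field. Lemma \ref{lem:semisimple} or Lemma \ref{lem:centralizer} gives $D$-invariant sets $\cY_p\subset\cL_p$ that contain $x_0$ and satisfy $\|1_{\cY_p}f\|\ll\|f-1_{\cY_p}f\|$. Every $x\in\cL$ agrees with $x_0$ at almost all primes, so $1_{\cY_p}f\to f$ by dominated convergence. Again $f=0$.
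\end{proof}

The next result is a bound for tubes of the kind proved by Bourgain and Lindenstrauss \cite{BL} and by Silberman and Venkatesh \cite{SV2}. It allows singular $\xi$, and it holds uniformly inside every Hecke-invariant set. Here a Borel subset of $\fX$ is called \emph{Hecke-invariant} if its preimage in $G$ is invariant under $\Delta$.

\begin{prop}\label{prop:tube}
Let $\delta_0>0$. There is $\delta_1>0$ with the following property. Let $\Omega\subset G$ be compact, let $g_0\in\Omega$, and for $\varepsilon>0$ let $\mathcal U$ be the image in $\fX$ of $\{g\in\Omega:\|\xi_g-\xi_{g_0}\|\leq\varepsilon\}$. Then, for every Hecke-invariant set $\cZ$,
$$
\mu(\mathcal U\cap\cZ)\ll\varepsilon^{\delta_1}\int_\cZ e^{\delta_0\hgt}\,d\mu,
$$
with a constant that does not depend on $g_0$, $\varepsilon$, or $\cZ$.
\end{prop}

\begin{proof}
We may assume that $\varepsilon$ is small. Put $\eta:=\varepsilon^{1/(2\dim\fg)}$. By Dirichlet's theorem there are an integer $1\leq k\leq\varepsilon^{-1/2}$ and $s\in\fg(\Z)$ with $\|s-k\xi_{g_0}\|\ll\eta$. Since $\tr(\xi^2)>0$, we have $0<\tr(s^2)\ll\varepsilon^{-1}$. Let $D$ be the centralizer of $s$ in $\Delta$. For a suitable constant $C$, the $D$-invariant set
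$$
\cZ':=\{g\in G:\ \Gamma g\in\cZ,\ \|g^{-1}sg-k\xi\|\leq C\eta\}
$$
covers $\mathcal U\cap\cZ$. For $x\in\cL$, let $\mathrm{den}(x)$ be the least positive integer $m$ with $msx\subset x$. Define $R$ by $e^{4n^2R}=\eta^{-1/2}$, and put $Q:=e^{\kappa R}$, with $\kappa>0$ small in terms of $n$ and $\delta_0$.

We claim that
$$
\Sigma:=D\backslash\{(g,x):\ g\in\cZ',\ \mathrm{den}(x)\leq(2Q)^4,\ \hgt(g,x)\leq R\}
$$
injects into $\fX$. Suppose that $(g,x)$ and $(\gamma g,\gamma x)$ both satisfy these conditions. Then $g^{-1}(s-\gamma^{-1}s\gamma)g$ has norm $O(\eta)$, and its multiple by a positive integer at most $(2Q)^8$ maps the lattice $g^{-1}x$ into itself. The nonzero vectors of this lattice have length at least $e^{-(2n-1)R}$. By Minkowski's theorem it contains a basis of $\R^{2n}$ of vectors of length $O(e^{(2n-1)^2R})$. Since $Q^8\eta e^{4n^2R}$ is small, the endomorphism vanishes. So $\gamma\in D$, as claimed.

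Let $p$ run over the primes in $[Q,2Q]$ that do not divide $N\tr(s^2)$. There are $\gg Q/\log Q$ of them. Let $f_p$ be the restriction of $\phi$ to the part of $\Sigma$ where $\mathrm{den}(x)\mid p^4$, and let $e$ be its restriction to the part where $\mathrm{den}(x)=1$. Then $\|e\|^2\geq\mu(\mathcal U\cap\cZ)$.

Apply Lemma \ref{lem:centralizer} to $f_p$, with $\lambda$ the eigenvalue of $A$. The neighbors of a point with $o\leq2$ have $o\leq4$. So $1_{\{o\leq2\}}(A-\lambda)f_p$ arises only from the cutoff in $\hgt$, and it involves only points with $\hgt\geq R/2$. As $\|A-\lambda\|\ll Q^n$, we get
$$
\|e\|^2\ll\|f_p-e\|^2+Q^{2n}\mu(\cZ\cap\{\hgt\geq R/2\}).
$$
The functions $f_p-e$ have disjoint supports in $\Sigma$, so the sum of their square norms is at most $\mu(\cZ)$. Averaging over $p$ gives
$$
\|e\|^2\ll\Bigl(\frac{\log Q}Q+Q^{2n}e^{-\delta_0R/2}\Bigr)\int_\cZ e^{\delta_0\hgt}\,d\mu .
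$$
For small $\kappa$ the first factor is bounded by a positive power of $\varepsilon$.
\end{proof}

\section{Quantum limits}\label{sec:limit}

We first determine the Hecke measures that are invariant under a flow. Theorem \ref{main} then follows by a microlocal lift.

\begin{thm}\label{thm:rigidity}
Let $\xi\in\fg(\R)$ be a nonzero symmetric matrix. Let $\mu$ be a Hecke measure that is invariant under right translation by $a:=\exp\xi$, and suppose that $\int e^{\delta_0\hgt}d\mu<\infty$ for some $\delta_0>0$. Then $\mu$ is the Haar measure of $\fX$.
\end{thm}

Put $G^-:=\{u\in G:a^{-k}ua^k\to1\text{ as }k\to\infty\}$. We use the following standard results on a finite $a$-invariant measure on an arithmetic quotient of $G$.

\begin{enumerate}[(E1)]
\item The measure has leafwise measures $\fm(y)$. These are Radon measures on $G^-$, defined up to scalars, that describe its conditional measures along $u\mapsto yu$. They satisfy $\fm(ya)=a^{-1}\fm(y)a$ and $\fm(y)=u\,\fm(yu)$ whenever the points involved lie in a fixed conull set. If they are almost all right invariant under a closed subgroup of $G^-$, then so is the measure. See \cite[\S\S6, 7]{EL}.

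\item By Hopf's argument, an $a$-invariant function is constant along $G^-$-orbits on a conull set. So the leafwise measures do not change when one multiplies by an $a$-invariant density or passes to a typical ergodic component.

\item An ergodic measure has a countable generating partition $\cP$ of finite entropy such that, on a conull set, each atom of $\cP_1^\infty$ lies in a $G^-$-orbit \cite[Proposition 7.44]{EL}. Here $\cP_k^l:=\bigvee_{k\leq i\leq l}\cP a^{-i}$.

\item Let $u(t)$ be a unipotent one-parameter group. If $gu(t)g^{-1}$ lies in no proper $\Q$-subgroup, then the orbit $\Gamma gu(t)$ is equidistributed for the Haar measure. This is Ratner's theorem \cite{Ratner}, combined with \cite[Proposition 3.2]{Shah}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
\emph{Step 1. The leafwise measures are Hecke-invariant.} The corresponding statement in degree $1$ is due to Lindenstrauss \cite{Lin}. Let $x,x'\in\cL$. Then $\mu_{x,x}$ and $\mu_{x',x'}$ define finite $a$-invariant measures on the quotient of $G$ by the common stabilizer of $x$ and $x'$ in $\Delta$. Each has an $a$-invariant density with respect to their sum. By (E2), each has the same leafwise measures as the sum.

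So for $\tilde\mu$-almost all $g$, the leafwise measure of $\mu_{x,x}$ at $g$ is the same for all $x$ with $\phi(g,x)\neq0$. This gives a $\Delta$-invariant Borel version of the map $\fm$ for $\mu$. Let $\cA$ be the $\sigma$-algebra generated by the maps $y\mapsto\fm(ya^k)$ for $k\in\Z$. It is countably generated and $a$-invariant, and it consists of Hecke-invariant sets.

\smallskip
\emph{Step 2. Almost every ergodic component $m$ has $h_m(a\,|\,\cA)>0$.} Let $\mathfrak K\subset\fX$ be compact, and let $B\subset G$ be a ball around $1$ such that $b\mapsto yb$ is injective on $B$ for all $y\in\mathfrak K$. We use Ma\~n\'e's construction \cite{Mane}. Divide the set of points of $\mathfrak K$ with first return time $k$ into $e^{O(k)}$ pieces, so small that any two points of a piece have the form $y$, $yb$ with $a^{-i}ba^i\in B$ for $0\leq i\leq k$. Together with $\fX\setminus\mathfrak K$, these pieces form a partition $\cP$. Its entropy is finite, since the return time is integrable.

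For almost every $y\in\mathfrak K$ and all large $T$, the orbit of $y$ visits $\mathfrak K$ between the times $-T$ and $-T/2$. The atom $\cP_{-T}^T(y)$ then consists of points $yb$ with $a^{-i}ba^i\in B$ for $|i|\leq T/2$. The blocks of such $b$ between different eigenspaces of $\xi$ are $O(e^{-cT})$, where $c=c(\xi)>0$. So the atom lies in a set $\mathcal U$ as in Proposition \ref{prop:tube}, with $\varepsilon\ll e^{-cT}$.

Let $\cQ\subset\cA$ be a finite partition. Apply the proposition to the Hecke-invariant set $\cZ=\cQ_{-T}^T(y)$. This gives
$$
\frac{\mu\bigl((\cP\vee\cQ)_{-T}^T(y)\bigr)}{\mu\bigl(\cQ_{-T}^T(y)\bigr)}\ll e^{-c\delta_1T}\;\mathbb E_\mu\bigl(e^{\delta_0\hgt}\,\big|\,\cQ_{-T}^T\bigr)(y).
$$
The last factor is almost surely bounded in $T$, by martingale convergence. Let $m$ be the ergodic component of $y$. The Shannon-McMillan theorem and Pinsker's formula show that, for almost every $y\in\mathfrak K$,
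$$
H_m\bigl(\cP\,\big|\,\cP_1^\infty\vee\cQ_{-\infty}^\infty\bigr)=h_m(a,\cP\vee\cQ)-h_m(a,\cQ)\geq\frac{c\delta_1}2 .
$$
The bound does not depend on $\cQ$. Let $\cQ$ increase to $\cA$, and then let $\mathfrak K$ increase to $\fX$. The claim follows.

\smallskip
\emph{Step 3. Unipotent invariance.} Let $I_y$ be the closed subgroup of those $u\in G^-$ for which $u\,\fm(y)$ is proportional to $\fm(y)$. Then $I_{ya}=a^{-1}I_ya$. Fix a typical ergodic component $m$, and suppose that $I_y$ is trivial $m$-almost everywhere. By (E1), the map $\fm$ is then injective on each $G^-$-orbit, within a conull set. For the generator $\cP$ of (E3), the $\sigma$-algebra $\cP_1^\infty\vee\cA$ therefore separates points. So $h_m(a\,|\,\cA)=0$, contrary to Step 2. By ergodicity, $I_y\neq1$ almost everywhere.

We now apply Poincar\'e recurrence three times. The infimum of $\|\log u\|$ over $1\neq u\in I_y$ tends to $0$ along forward orbits. So it vanishes, and the identity component $I_y^\circ$ is nontrivial. The factor of proportionality is a character of $I_y^\circ$. If it were nontrivial, the norm of its differential would tend to infinity along forward orbits. So it is trivial. Finally, $\mathrm{Ad}(a)$ is diagonalizable with positive eigenvalues, so its recurrent points on a Grassmannian are fixed. Hence $a$ normalizes $I_y^\circ$, and by ergodicity $I_y^\circ$ equals a fixed group $I$ for $m$-almost all $y$.

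Since $I_y=uI_{yu}u^{-1}$, the measure $\fm(y)$ is supported on the normalizer of $I$. Its left invariance under the unipotent group $I$ thus implies right invariance. By (E1) and (E2), $m$ is invariant under $I$. Choose a one-parameter subgroup $u(t)$ of $I$ that is normalized by $a$.

\smallskip
\emph{Step 4. Conclusion.} We argue as Margulis and Tomanov do in \cite{MT}. Let $\fh_g$ be the Lie algebra of the smallest $\Q$-subgroup that contains $gu(t)g^{-1}$. The subspace $g^{-1}\fh_gg$ depends only on $\Gamma g$, and replacing $g$ by $ga$ conjugates it by $a$. By recurrence on the Grassmannian, it is normalized by $a$, hence by $\xi$, for $m$-almost all $\Gamma g$.

So $\xi_g$ lies in the normalizer of $\fh_g$, which is a rational subspace of $\fg$. By Proposition \ref{prop:rational}, this normalizer is $\fg$. Thus $\fh_g$ is a nonzero ideal, and $\fh_g=\fg$. By (E4), $m$-almost every $u(t)$-orbit is equidistributed for the Haar measure. Since $m$ is invariant under $u(t)$, it is the Haar measure, and so is $\mu$.
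\end{proof}

We can now prove the theorem of the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Phi_j$ be the cusp form on $\fX$ attached to $F_j$, viewed as a $\Delta$-invariant function on $G\times\cL$. By Theorem \ref{thm:cusp}, the probability measures $|\Phi_j|^2dg$ are tight. So it suffices to show that every weak limit $\mu$ is the Haar measure. The same theorem gives $\int e^{\delta\hgt/4}d\mu<\infty$. Each Hecke operator is bounded, so after passing to a subsequence all Hecke eigenvalues converge.

Let $\fg(\R)=\mathfrak k\oplus\mathfrak p$ be the decomposition into antisymmetric and symmetric matrices, with orthonormal bases $(K_i)$ and $(X_i)$. The operator $\tr\Omega_{\alpha,\beta}$ corresponds to a nonzero multiple of the Casimir operator $\mathcal C=\sum X_i^2-\sum K_i^2$, plus a constant. The algebra $\mathfrak k$ acts on all $\Phi_j$ by the same character. Hence $\mathcal C\Phi_j=-\hbar_j^{-2}\Phi_j$ with $\hbar_j\to0$.

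Identify $T^*G$ with $G\times\fg(\R)$ by left translation and the trace form. After passing to a further subsequence, the pairs $\Phi_j(\cdot,x)$, $\Phi_j(\cdot,y)$ have joint semiclassical measures $\hat\mu_{x,y}$ on $T^*G$ for all $x,y\in\cL$ (see \cite[Chapter 5]{Zworski}). They form a positive semidefinite matrix, they are $\Delta$-equivariant, and they satisfy the limiting Hecke relations in $x$.

The operator $\mathcal C+2\sum K_i^2$ is elliptic, so no mass is lost in the fibers, and $\hat\mu_{x_0,x_0}$ projects to the lift of $\mu$. Since $\hbar_jK_i\Phi_j\to0$ and $(\hbar_j^2\mathcal C+1)\Phi_j=0$, the measures are supported on $G\times\mathbb S$, where $\mathbb S$ is the unit sphere of $\mathfrak p$. They are invariant under the Hamiltonian flow of the symbol of $\mathcal C$, which up to a change of speed is $(g,\xi)\mapsto(g\exp(t\xi),\xi)$.

The variable $\xi$ is fixed by this flow and by $\Delta$, and the Hecke relations do not involve it. Disintegrate the countably many measures $\hat\mu_{x,y}$ with respect to $\xi$. We obtain $\mu=\int_{\mathbb S}\mu^\xi\,d\vartheta(\xi)$ for a probability measure $\vartheta$, where almost every $\mu^\xi$ is a Hecke measure that is invariant under $\exp\xi$ and satisfies $\int e^{\delta\hgt/4}d\mu^\xi<\infty$. By Theorem \ref{thm:rigidity}, almost every $\mu^\xi$ is the Haar measure. Hence so is $\mu$.
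\end{proof}

\begin{remarks}
\
\begin{enumerate}[(1)]
\item The proof shows that $|\Phi_j|^2dg$ equidistributes on $\Gamma\backslash G$, and not only on $\Gamma\backslash\HH_n$.
\item The type enters only through the estimate $\hbar_j^2\|\sum K_i^2\Phi_j\|\to0$. So the result also holds for vector-valued cusp forms, and for weights that grow more slowly than the square root of the Casimir eigenvalue $\hbar_j^{-2}$.
\end{enumerate}
\end{remarks}

\begin{thebibliography}{99}

\bibitem{BK}
{\sc Benoist, Y., and Kobayashi, T.}
Tempered reductive homogeneous spaces.
{\em J. Eur. Math. Soc. \bf 17} (2015), 3015--3036.

\bibitem{BL}
{\sc Bourgain, J., and Lindenstrauss, E.}
Entropy of quantum limits.
{\em Comm. Math. Phys. \bf 233} (2003), 153--171.

\bibitem{BRR}
{\sc Bringmann, K., Raum, M., and Richter, O.}
Kohnen's limit process for real-analytic Siegel modular forms.
{\em Adv. Math. \bf 231} (2012), 1100--1118.

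\bibitem{FS1}
{\sc de Faveri, A., and Shem-Tov, Z.}
Non-escape of mass for arithmetic quantum limits on hyperbolic $4$-manifolds.
arXiv:2405.04221.

\bibitem{FS2}
{\sc de Faveri, A., and Shem-Tov, Z.}
Mass equidistribution for lifts on hyperbolic $4$-manifolds.
arXiv:2603.01817.

\bibitem{EL}
{\sc Einsiedler, M., and Lindenstrauss, E.}
Diagonal actions on locally homogeneous spaces.
In {\em Homogeneous flows, moduli spaces and arithmetic}, Clay Math. Proc. {\bf 10}. Amer. Math. Soc., 2010, pp.~155--241.

\bibitem{EMM}
{\sc Eskin, A., Margulis, G., and Mozes, S.}
Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture.
{\em Ann. of Math. \bf 147} (1998), 93--141.

\bibitem{Host}
{\sc Host, B.}
Nombres normaux, entropie, translations.
{\em Israel J. Math. \bf 91} (1995), 419--428.

\bibitem{JLS}
{\sc J\"a\"asaari, J., Lester, S., and Saha, A.}
Mass equidistribution for Saito-Kurokawa lifts.
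arXiv:2309.13009.

\bibitem{Kohnen}
{\sc Kohnen, W.}
Non-holomorphic Poincar\'e-type series on Jacobi groups.
{\em J. Number Theory \bf 46} (1994), 70--99.

\bibitem{Lin}
{\sc Lindenstrauss, E.}
Invariant measures and arithmetic quantum unique ergodicity.
{\em Ann. of Math. \bf 163} (2006), 165--219.

\bibitem{Maass}
{\sc Maass, H.}
{\em Siegel's modular forms and Dirichlet series}.
Lecture Notes in Math. {\bf 216}. Springer, 1971.

\bibitem{Macdonald}
{\sc Macdonald, I.}
{\em Spherical functions on a group of $p$-adic type}.
Ramanujan Institute, Madras, 1971.

\bibitem{Mane}
{\sc Ma\~n\'e, R.}
A proof of Pesin's formula.
{\em Ergodic Theory Dynam. Systems \bf 1} (1981), 95--102.

\bibitem{MT}
{\sc Margulis, G., and Tomanov, G.}
Measure rigidity for almost linear groups and its applications.
{\em J. Anal. Math. \bf 69} (1996), 25--54.

\bibitem{Marshall}
{\sc Marshall, S.}
Upper bounds for Maass forms on semisimple groups.
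arXiv:1405.7033.

\bibitem{MuT}
{\sc Mui\'c, G., and Tadi\'c, M.}
Unramified unitary duals for split classical $p$-adic groups; the topology and isolated representations.
In {\em On certain $L$-functions}, Clay Math. Proc. {\bf 13}. Amer. Math. Soc., 2011, pp.~375--438.

\bibitem{Ratner}
{\sc Ratner, M.}
Raghunathan's topological conjecture and distributions of unipotent flows.
{\em Duke Math. J. \bf 63} (1991), 235--280.

\bibitem{RS}
{\sc Rudnick, Z., and Sarnak, P.}
The behaviour of eigenstates of arithmetic hyperbolic manifolds.
{\em Comm. Math. Phys. \bf 161} (1994), 195--213.

\bibitem{Rudolph}
{\sc Rudolph, D.}
$\times2$ and $\times3$ invariant measures and entropy.
{\em Ergodic Theory Dynam. Systems \bf 10} (1990), 395--406.

\bibitem{Shah}
{\sc Shah, N.}
Uniformly distributed orbits of certain flows on homogeneous spaces.
{\em Math. Ann. \bf 289} (1991), 315--334.

\bibitem{SS1}
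{\sc Shem-Tov, Z., and Silberman, L.}
Arithmetic quantum unique ergodicity for products of hyperbolic $2$- and $3$-spaces.
arXiv:2206.05955.

\bibitem{SS2}
{\sc Shem-Tov, Z., and Silberman, L.}
Homogeneity of arithmetic quantum limits for hyperbolic $4$-manifolds.
arXiv:2402.18218.

\bibitem{SV1}
{\sc Silberman, L., and Venkatesh, A.}
On quantum unique ergodicity for locally symmetric spaces.
{\em Geom. Funct. Anal. \bf 17} (2007), 960--998.

\bibitem{SV2}
{\sc Silberman, L., and Venkatesh, A.}
Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras.
arXiv:1606.02267.

\bibitem{Sound}
{\sc Soundararajan, K.}
Quantum unique ergodicity for $\mathrm{SL}_2(\Z)\backslash\HH$.
{\em Ann. of Math. \bf 172} (2010), 1529--1538.

\bibitem{Zworski}
{\sc Zworski, M.}
{\em Semiclassical analysis}.
Grad. Stud. Math. {\bf 138}. Amer. Math. Soc., 2012.

\end{thebibliography}

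\end{document}
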